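\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\even}{\mathrm{even}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\dbb}[1]{[\![#1]\!]}
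\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Spectral decomposition of A-model nc-Hodge structures]{Rationality and Integrality of the Spectral Decomposition of A-model nc-Hodge Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral decomposition splits the cohomology of a smooth complex projective variety into atoms, which are representations of the Hodge group over a large algebraically closed field. We prove, for every such variety, that each atom has a rational character. We also prove that for every prime $p$ the decomposition can be realized on topological $K$-theory with coefficients in an unramified extension of $\bbZ_p$. Both statements are predicted by the conjectural Betti data of the A-model. The proofs use quantum $K$-theory at roots of unity and assume no convergence.

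As an application, for an $n$-fold with $h^{n,0}=h^{n-2,0}=0$, we prove the $\bbQ$-structure axiom of Katzarkov--Kontsevich--Pantev on the part of $H^n$ of Hodge level $n-2$, together with a canonical splitting over $\bbZ$. In particular, the atoms of a rationally connected threefold decompose its intermediate Jacobian into a product of principally polarized abelian varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An nc-Hodge structure in the sense of \cite{KKP} has a de Rham part, which is a connection with an irregular singularity, and a Betti part, which is a rational local system compatible with the Stokes filtration. The de Rham part splits formally according to the eigenvalues of the leading term of the connection. Yu and Zhang \cite{YZ} showed that the topological Laplace transform turns this \emph{spectral decomposition} into the vanishing cycle decomposition of a constructible sheaf of $\bbQ$-vector spaces. So whenever the Betti part exists, the summands have rational structures, however irrational the eigenvalues may be.

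For the B-model the Betti part comes from topology. For the A-model of a smooth projective variety $X$, the de Rham part is the quantum connection, and the candidate for the Betti part is topological $K$-theory twisted by the Gamma class \cite{Iritani-integral,KKP}. Its compatibility with the Stokes filtration, called the \emph{$\bbQ$-structure axiom}, is a conjecture \cite[\S 3.1]{KKP}. For this reason the summands $H_\alpha$ of the spectral decomposition, which are the Hodge atoms used in birational geometry \cite{KKPY}, are only known to be representations of the Hodge group over an algebraically closed field. Much more is expected:
\begin{enumerate}[wide]
\item By the $\bbQ$-structure axiom, each $H_\alpha$ should come from a rational Hodge structure.
\item By Kontsevich's proposal that the spectral decomposition lifts to a semi-orthogonal decomposition of $D^b(X)$ (see \cite{HL,SS}), the lattice of topological $K$-theory should be a direct sum of integral Hodge structures realizing the $H_\alpha$.
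\end{enumerate}

We prove (1) up to a Schur index, and a $p$-adic form of (2) for every prime $p$, for all smooth projective varieties. We now state the results.

\medskip
\paragraph*{\bfseries Rationality of atoms}

Let $G$ be the Hodge group of $H=H^*(X,\bbQ)$, and let $\Omega$ be an algebraic closure of the field of functions of the Novikov variables and of a generic Hodge class $\tau$. The \emph{atoms} $H_\alpha\subset H\otimes\Omega$ are the generalized eigenspaces of quantum multiplication by the Euler vector field (see Section~\ref{sec:spectral}). Hodge structures are considered up to Tate twist.

\begin{theorem}[Theorem \ref{thm:rational}, Corollary \ref{cor:rational}]\label{intro:rational}
Let $X$ be a smooth complex projective variety. Then Galois conjugate irreducible representations of $G_{\Qbar}$ occur in each atom $H_\alpha$ with the same multiplicity. Consequently $H_\alpha^{\oplus s}$ is the extension of scalars of a rational Hodge structure, where $s$ is the least common multiple of the Schur indices of the simple Hodge structures in $H$. If these have commutative endomorphism algebras, then $s=1$.
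\end{theorem}

This does not follow from the rationality of Gromov--Witten invariants, which only says that the Galois group permutes the atoms and the representations simultaneously. For instance, it would allow a Hodge structure with multiplication by $\sqrt2$ to be cut into two halves lying in two atoms with eigenvalues $\pm\sqrt2\,Q^d$. The theorem excludes this. In particular, a simple rational Hodge structure that occurs once in $H$ lies in a single atom.

\medskip
\paragraph*{\bfseries Integrality of atoms}

Let $K\subset H$ be the image of the topological $K$-group $K^0(X)\oplus K^1(X)$ under the Chern character. Write $\bbZ_{p^f}$ for the unramified extension of $\bbZ_p$ of degree $f$.

\begin{theorem}[Theorem \ref{thm:integral}, Corollary \ref{cor:integral}]\label{intro:integral}
Let $X$ be a smooth complex projective variety and $p$ any prime. For some $f$ there is a decomposition
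\[K\otimes\bbZ_{p^f}=\bigoplus_\alpha K_\alpha,\]
indexed by the atoms, whose projectors commute with $G$, such that every irreducible representation of $G_{\Qbar}$ has the same multiplicity in $K_\alpha\otimes\Qbar_p$ as in $H_\alpha$.
\end{theorem}

The theorem has content at the primes where different Hodge substructures are glued together in $K$. It says that such congruences prevent the atoms from splitting.

\medskip
\paragraph*{\bfseries The $\bbQ$-structure axiom in Hodge level $n-2$}

Suppose that $X$ has dimension $n\ge3$ and that $h^{n,0}=h^{n-2,0}=0$, for example that $X$ is rationally connected. Let $N\subset H^n(X,\bbQ)$ be the smallest Hodge substructure whose complexification contains $H^{n-1,1}$. It is $H^3$ for a threefold, and the transcendental part of $H^4$ for a fourfold. On $N$ the decompositions above become canonical and global.

\begin{theorem}[Theorem \ref{thm:level}, Corollary \ref{cor:jacobian}]\label{intro:level}
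The spectral decomposition of $N$ is the extension of scalars of an orthogonal decomposition $N=\bigoplus_\alpha N_\alpha$ into rational Hodge substructures, and
\[N\cap K=\bigoplus_\alpha\,(N_\alpha\cap K).\]
Wherever it converges, the summand $N$ of the quantum connection satisfies the $\bbQ$-structure axiom. For $n=3$, the intermediate Jacobian is canonically a product of principally polarized abelian varieties indexed by the atoms.
\end{theorem}

We do not prove the $\bbQ$-structure axiom on all of $H$. Outside $N$ the isomorphisms in Theorems \ref{intro:rational} and \ref{intro:integral} are not canonical, and we do not know how to achieve $s=1$ and $f=1$ in general.

\medskip
\paragraph*{\bfseries Quantum $K$-theory at roots of unity}

Gromov--Witten invariants have denominators, so the quantum connection cannot in general be reduced modulo $p$. We use instead the $q$-difference operator $A(q)$ of permutation-equivariant quantum $K$-theory, which has integer coefficients. The argument has three steps.
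\begin{enumerate}[wide]
\item The spectral decomposition of $A(1)$ is conjugate to that of quantum cohomology (Proposition~\ref{prop:eigenvalues}).
\item At a root of unity of order $m$, the $m$-th iterate of the difference operator is conjugate to $A(1)$ with all variables raised to the power $m$ (Theorem~\ref{thm:curvature}). The conjugating matrix commutes with $G$, and the substitution does not act on the coefficients.
\item For $m=p$, reduction modulo $p$ compares this substitution with the Frobenius map, which does act on the coefficients. This gives rationality. For $m=p^k$ with $k$ large, a congruence for cyclic traces shows that the spectrum on a lattice is determined by the reduction of the lattice modulo $p$. This gives integrality.
\end{enumerate}

\medskip
\paragraph*{\bfseries Related works}

For semisimple quantum cohomology, the $\bbQ$-structure axiom is implied by Gamma conjecture II of Galkin--Golyshev--Iritani \cite{GGI}. Sanda--Shamoto \cite{SS} formulated a non-semisimple version and proved it for Fano complete intersections in projective spaces. We refer to \cite{Lectures} for the place of the axiom in the theory of atoms. Iritani \cite{Iritani-notes} showed that his blowup decomposition \cite{Iritani-blowup} is equivariant for the Hodge group and is essentially defined over a cyclotomic field.

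Our main external input is the adelic characterization of quantum $K$-theory by Givental--Tonita \cite{GT} and Givental \cite{Givental-X}. The difference operator is studied in \cite{GT,IMT}. The relation in step (2) is known for quasimap theories by Koroteev--Smirnov \cite{KSm} and Bai--Lee \cite{BL}. It is the analogue of the relation between $p$-curvature and quantum Steenrod operations, used by Chen \cite{Chen} to prove that the quantum connection of a monotone symplectic manifold has exponential type (see also \cite{PS}). Similar conditions at roots of unity appear in the admissible series of Kontsevich--Soibelman \cite[\S 6]{KS} and in the Habiro modules of \cite{GSWZ}.

\section{Review of the spectral decomposition}\label{sec:spectral}

In this section, we recall the atoms following \cite{KKPY}, restate our goals in terms of modules over a finite dimensional algebra, and reduce to even cohomology.

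Let $X$ be a connected smooth complex projective variety of dimension $n$, and let $K\subset H=H^*(X,\bbQ)$ be as above. The \emph{Hodge group} $G\subset\mathrm{GL}(H)$ is the smallest $\bbQ$-subgroup whose real points contain the circle acting on $H^{a,b}$ with weight $a-b$. It is reductive, and $H^G$ is the ring of Hodge classes. Since virtual classes are algebraic, Gromov--Witten invariants are $G$-invariant (see \cite{Iritani-notes}).

\begin{notation}
Choose a homogeneous basis $\{h_i\}$ of $H^G$ and write $\tau=\sum\tau^ih_i$. Novikov variables $Q^d$ are indexed by the effective classes in $H_2(X,\bbZ)/\text{torsion}$. By the dimension axiom, the quantum product $\star=\star_\tau$ is defined over the domain
\[R=\bbQ[\tau^i:\deg h_i>2]\dbb{Q,\ \tau^i:\deg h_i\le2}.\]
Let $\Omega\supset\Qbar$ be an algebraic closure of $\Frac R$. Put $\partial_i=\partial/\partial\tau^i$, and for a divisor class $D$ let $\partial_D$ be the derivation with $\partial_DQ^d=(D\cdot d)Q^d$. The grading operator and the Euler operator are
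\[\mu=\tfrac12(\deg-n),\qquad U=\Big(c_1(X)+\sum_i\big(1-\tfrac12\deg h_i\big)\tau^ih_i\Big)\star.\]
\end{notation}

The quantum connection is $\nabla_{\partial_i}=\partial_i+z^{-1}h_i\star$, $\nabla_{z\partial_z}=z\partial_z-z^{-1}U+\mu$. Its flatness and the divisor equation give
\begin{equation}\label{eq:flat}
\partial_iU=h_i\star{}+[h_i\star,\mu],\qquad \partial_DU=D\star{}+[D\star,\mu].
\end{equation}

\begin{definition}
Let $\cA\subset\End_G(H)$ be the $\bbQ$-subalgebra generated by $\mu$ and by the coefficients of all the series $h_i\star$. Let $\cO=\cA\cap\End(K)$, which is an order in $\cA$.
\end{definition}

The algebra $\cA$ contains the cup products with Hodge classes and the projectors onto the $H^j(X,\bbQ)$.

\begin{definition}
The commutative $\Omega$-algebra $(H^G\otimes\Omega,\star)$ is a product of local algebras, which we index by $\alpha$. Let $\chi_\alpha\colon H^G\otimes\Omega\to\Omega$ be the character of the factor $\alpha$, and let $e_\alpha\in\cA\otimes\Omega$ be quantum multiplication by its unit. The \emph{atom} $H_\alpha$ is the representation $e_\alpha(H\otimes\Omega)$ of $G$. We denote by $u_\alpha$ the only eigenvalue of $U$ on $H_\alpha$.
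\end{definition}

\begin{lemma}\label{lem:derivative}
We have $\chi_\alpha(h_i)=\partial_iu_\alpha$ and $\chi_\alpha(D)=\partial_Du_\alpha$. In particular the $u_\alpha$ are pairwise distinct, and the atoms are the generalized eigenspaces of $U$.
\end{lemma}

\begin{proof}
The operator $\partial_ie_\alpha$ maps the image of $e_\alpha$ to its kernel and conversely. Since $U$ preserves both, $\tr(\partial_ie_\alpha\cdot U)=0$. Since $e_\alpha$ commutes with $h_i\star$, we have $\tr(e_\alpha[h_i\star,\mu])=0$. So \eqref{eq:flat} gives $\partial_i\tr(e_\alpha U)=\tr(e_\alpha\,h_i\star)$, and we divide by $\dim H_\alpha$. The proof for $D$ is the same. Thus $u_\alpha$ determines $\chi_\alpha$.
\end{proof}

By a \emph{module} we mean a finite dimensional $\cA\otimes\Qbar$-module $W$. We put
\[m_\alpha(W)=\dim_\Omega e_\alpha(W\otimes_{\Qbar}\Omega).\]
For $\gamma\in\Gal(\Qbar/\bbQ)$, the conjugate module $W^\gamma$ is obtained by applying $\gamma$ to the matrices by which $\cA$ acts.

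\begin{definition}\label{def:properties}
\begin{enumerate}[wide]
\item The spectral decomposition is \emph{rational} if $m_\alpha(W^\gamma)=m_\alpha(W)$ for all $\alpha$, $W$ and $\gamma$.
\item Fix a prime $p$ and an embedding $\Qbar\subset\Qbar_p$. The spectral decomposition is \emph{$p$-integral} if for some $f$ there are orthogonal idempotents $\varepsilon_\alpha\in\cO\otimes\bbZ_{p^f}$ with sum $1$, such that $\varepsilon_\alpha$ has rank $m_\alpha(W)$ on $W\otimes\Qbar_p$ for every module $W$.
\end{enumerate}
\end{definition}

The same definitions make sense for the even part, with $\cA$ replaced by its image $\cA^\even$ in $\End(H^\even)$ and $K$ by $K\cap H^\even$.

\begin{lemma}\label{lem:even}
If one of the properties in Definition~\ref{def:properties} holds for the even part of every smooth projective variety, then it holds for the full cohomology of every smooth projective variety.
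\end{lemma}

\begin{proof}
Choose an elliptic curve $C$ such that no Tate twist of $H^1(C)$ occurs in $H^*(X)$. Then the ring of Hodge classes of $X\times C$ is $H^G\otimes H^\even(C)$. Rational curves in $C$ are constant, so the quantum product of $X\times C$ is the $H^*(C)$-linear extension of that of $X$. In particular $H^\even(X)\otimes H^2(C)$ is stable under $\cA^\even(X\times C)$. The quotient of $H^\even(X\times C)$ by it is
\[H^\even(X)\oplus\big(H^\odd(X)\otimes H^1(C)\big).\]
On this quotient $(h_i\otimes1)\star$ acts as $h_i\star$, and $(h_i\otimes\mathrm{pt})\star$ acts as zero. The grading operator acts as $\mu-\frac12$ on the first summand and as $\mu$ on the second, which is a polynomial in $\mu$. We obtain a homomorphism $\rho\colon\cA^\even(X\times C)\to\cA(X)$. It respects the orders, by the K\"unneth formula in $K$-theory.

The quantum algebra of Hodge classes of $X\times C$ is a square-zero extension of a base change of that of $X$. So the two have the same local factors, and $\rho$ sends $e_\alpha$ to $e_\alpha$. Now rationality for $X$ follows by pulling back modules along $\rho$, and $p$-integrality follows by applying $\rho$ to the $\varepsilon_\alpha$.
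\end{proof}

In Sections \ref{sec:QK} and \ref{sec:difference}, and in the proofs of Theorems \ref{thm:rational} and \ref{thm:integral}, the symbols $H$, $K$, $\cA$, $\cO$ refer to the even part.

\section{Review of quantum \texorpdfstring{$K$}{K}-theory}\label{sec:QK}

In this section, we recall the fundamental solution of permutation-equivariant quantum $K$-theory \cite{Lee,Givental-X} and the description of its poles.

\begin{notation}\label{not:lambda}
Choose topological vector bundles $V_i$ whose Chern characters form a basis of $H^G$, and put $t=\sum x_iV_i$ with formal variables $x_i$. Let $\Lambda=\bbQ\dbb{Q,x}$, with maximal ideal $\fm$. For $m\ge1$, let $F_m$ be the substitution
\[F_m(Q^d)=Q^{md},\qquad F_m(x_i)=x_i^m.\]
On series with coefficients in any ring, $F_m$ acts trivially on the coefficients. The Adams operation on $H$ is $\psi^m=m^{\deg/2}\in\cA$. We fix an ample line bundle $L$ and put $D=c_1(L)$. Let $\partial$ be the derivation of $\Lambda$ with $\partial Q^d=(D\cdot d)Q^d$ and $\partial x_i=0$. The \emph{weight} of $Q^dx^a$ is $D\cdot d+|a|$.
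\end{notation}

\begin{definition}
Let $X_{k,d}$ be the quotient of $\overline{\mathcal M}_{0,2+k}(X,d)$ by the symmetric group permuting the last $k$ markings, and let $\mathbb L_0$ be the cotangent line at the first marking. Define
\[T(q)\,a=a+\sum_{(k,d)\ne(0,0)}Q^d\,\ev_{0*}\Big(\frac{\cO^{\mathrm{vir}}_{X_{k,d}}}{1-q\mathbb L_0}\otimes\ev_1^*a\otimes\bigotimes_{j=2}^{k+1}\ev_j^*t\Big),\qquad a\in K.\]
\end{definition}

We will use the following standard properties.
\begin{enumerate}[wide,label=(T\arabic*)]
\item\label{T1} The coefficient of each nonconstant monomial in $T(q)$ is a rational function of $q$ that vanishes at $q=\infty$.
\item\label{T2} The expansion of $T(q)$ at $q=0$ lies in $\End(K)\dbb{q,Q,x}$, because push-forward in $K$-theory preserves integral classes. This is the reason for taking invariants of the symmetric group instead of dividing by $k!$.
\item\label{T3} $T(q)$ commutes with $G$. Indeed, Riemann--Roch for Deligne--Mumford stacks \cite{Toen} expresses $T(q)a$ by algebraic correspondences applied to $a$ and to the Hodge classes $\psi^j\ch(V_i)$.
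\item\label{T4} $T(q)\equiv1+t/(1-q)$ modulo $\fm^2$ and the Novikov variables.
\end{enumerate}

Let $M(\tau,z)$ be the cohomological counterpart of $T$, given by
\[(M(\tau,z)a,b)=(a,b)+\sum_{(k,d)\ne(0,0)}\frac{Q^d}{k!}\Big\langle a,\tau,\dots,\tau,\frac b{z-\bar\psi}\Big\rangle_{0,k+2,d},\]
where $\bar\psi$ is the cotangent class. It satisfies $M=1+O(z^{-1})$, $M1=1+\tau/z+O(z^{-2})$, $M|_{Q=0}=e^{\tau/z}$, and
\begin{equation}\label{eq:M}
z\partial_iM=M\circ(h_i\star),\qquad(z\partial_D+D)M=M\circ(D\star).
\end{equation}
As for $\star$, the coefficient of a monomial in $Q$ and in the coordinates of $\tau$ of degree $\le2$ is a polynomial in the other coordinates, and in $z^{-1}$. For $\tau\in H^G$, solving \eqref{eq:M} recursively shows that all coefficients of $M$ lie in $\cA$.

For $m\ge2$ put
\[T^{(m)}(q)=\psi^m\circ F_m\big(T(q^{m^2})\big)\circ(\psi^{m})^{-1}.\]

\begin{theorem}[Adelic characterization \cite{GT,Givental-X}]\label{thm:adelic}
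The coefficients of $T(q)$ have poles only at roots of unity, and their Laurent expansions have the following form.
\begin{enumerate}[wide]
\item Put $q=e^{-z}$. Then
\[T=\Delta\,M(\tau,z)\,P,\qquad P\in\End(H)\dbb{z,Q,x},\]
for some $\tau\in\tau_0+H\otimes\fm$. Here $\tau_0\in H^G$ has components only in degrees $\ge4$, and $\Delta$ is cup product with $e^{-\tau_0/z}$ times a unit of $H^G\dbb z$.
\item Let $\zeta$ be a root of unity of order $m\ge2$, and put $q=\zeta e^{-w}$. Then
\[T=\Delta_\zeta\,T^{(m)}P_\zeta,\qquad P_\zeta\in\End(H_\bbC)\dbb{w,Q,x},\]
where $\Delta_\zeta$ is cup product with a unit of $H^G_\bbC\dbb w$.
\end{enumerate}
\end{theorem}

The matrices $P$ and $P_\zeta$ are invertible, since $T\equiv1$ modulo $\fm$. The classes $\Delta$ and $\Delta_\zeta$ are explicit characteristic classes of the tangent bundle. We only use that they have the stated form and do not depend on $Q$ and $x$.

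\begin{remark}
The theorem is stated in \cite{Givental-X} for $J$-functions, and we explain the translation. There a sequence of inputs $(t_1,t_2,\dots)$ defines rational functions $f_r=J(t_r,t_{2r},\dots)$, where $t_r$ is attached to cycles of length $r$ of the permuted markings. The assertions for $f_1$ are the following. Its poles in $\bbC^*$ are roots of unity. Its expansion at $q=1$ lies on the cone of fake quantum $K$-theory. The expansion of $f_1(\zeta q^{1/m})$ at $q=1$ lies in $\Delta_\zeta$ times the $\Lambda$-span of $\Psi^m$ of the tangent space to this cone at $f_m$. The operation $\Psi^m$ acts by $\psi^m$, by $F_m$, and by $q\mapsto q^m$. The fake cone is $\Delta$ times the cohomological cone \cite{CG,GT}, so its tangent spaces are the spaces $\Delta M(\tau,z)H\dbb{z,Q,x}$.

Take $t_r=t$ for all $r$, so that $f_m=f_1$, and differentiate with respect to $t_1$ alone. The derivative of $f_1$ is $T$, while $f_m$ does not vary for $m\ge2$. This gives (1) and (2). The exponent $m^2$ comes from combining $q\mapsto q^m$ with the change of variable $\zeta q^{1/m}\mapsto q$.
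\end{remark}

\section{From quantum \texorpdfstring{$K$}{K}-theory to the spectral decomposition}\label{sec:difference}

In this section, we construct a difference operator with coefficients in the order $\cO$, and compute it at $q=1$ and at the other roots of unity. We first show that Theorem~\ref{thm:adelic} takes place inside $\cA$.

\begin{lemma}\label{lem:tau}
The series $\tau=\tau(Q,x)$ in Theorem~\ref{thm:adelic} lies in $H^G\otimes\Lambda$, and substituting it defines an injection $R\hookrightarrow\Lambda$.
\end{lemma}

\begin{proof}
A factorization of $\Delta^{-1}T$ into a factor $1+O(z^{-1})$ and an invertible factor regular in $z$ is unique. So $T$ determines $M(\tau,z)$, and hence $\tau$. Since $gM(\tau,z)g^{-1}=M(g\tau,z)$ for $g\in G$, property \ref{T3} shows that $\tau$ is fixed by $G$.

Comparing polar parts in \ref{T4} gives $\tau\equiv\tau_0+\sum x_i\ch(V_i)$ modulo $\fm^2$ and the Novikov variables. Therefore the substitution is an isomorphism $\bbQ\dbb{Q,\tau-\tau_0}\to\Lambda$. The ring $R$ embeds into the source by expanding at $\tau_0$.
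\end{proof}

From now on we regard $R$ as a subring of $\Lambda$, and $\Omega$ as a subfield of an algebraic closure of $\Frac\Lambda$.

\begin{lemma}\label{lem:inA}
The coefficients of $T$ and $P$ lie in $\cA$, and those of each $P_\zeta$ lie in $\cA\otimes\bbC$.
\end{lemma}

\begin{proof}
It suffices to prove this over $\bbC$. Denote the part of weight $k$ by a subscript $k$, and argue by induction on $k$. The case $k=0$ is clear. By Lemma~\ref{lem:tau}, the series $B=\Delta M(\tau,z)$ has coefficients in $\cA$, and $B_0$ is a unit of $\cA\dbb z$. For $k\ge1$ we have
\[T_k=B_0P_k+\sum_{j=1}^kB_jP_{k-j},\qquad T_k=\Delta_\zeta P_{\zeta,k}+\Delta_\zeta\sum_{j=1}^kT^{(m)}_jP_{\zeta,k-j}.\]
The term $T^{(m)}_j$ vanishes unless $m\mid j$, and then it involves only $T_{j/m}$, where $j/m<k$. So both sums over $j$ have coefficients in $\cA\otimes\bbC$, by induction. The first terms on the right are regular. Hence all the polar parts of $T_k$ have coefficients in $\cA\otimes\bbC$. By \ref{T1}, $T_k$ is the sum of its polar parts. The two equations now give the claim for $P_k$ and $P_{\zeta,k}$.
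\end{proof}

\begin{definition}
Let $q^\partial$ be the substitution $Q^d\mapsto q^{D\cdot d}Q^d$. We put
\[A(q)=T(q)^{-1}\,e^{-D}\,q^\partial\big(T(q)\big),\qquad \xi=D+\partial\tau\in H^G\otimes\Lambda.\]
For a root of unity $\zeta$ of order $m$, let $\sigma=\zeta^\partial$, an automorphism with $\sigma^m=1$. For a matrix $B$ of series in $Q$ and $x$, put
\[\mathsf N_\zeta(B)=B\cdot\sigma(B)\cdots\sigma^{m-1}(B).\]
\end{definition}

Modulo the Novikov variables, $\xi\star$ is the nilpotent operator $D\cup{}$. So its exponential is defined.

\begin{theorem}\label{thm:curvature}
\begin{enumerate}[wide]
\item We have $A(q)\in\cO[q]\dbb{Q,x}$.
\item $A(1)$ is conjugate to $\exp(-\xi\star)$ in $\cA\dbb{Q,x}$.
\item If $\zeta$ has order $m$, then $\mathsf N_\zeta(A(\zeta))$ is conjugate to $F_m(A(1))$ in $(\cA\otimes\bbC)\dbb{Q,x}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $B=\Delta M(\tau,z)$. By \eqref{eq:M} and the chain rule, for any matrix $Y$ we have
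\[(D+z\partial)(BY)=B\,(\xi\star{}+z\partial)Y.\]
Exponentiating and taking $Y=P$, we obtain for every $a\in\bbQ$
\begin{equation}\label{eq:Aa}
e^{-a(D+z\partial)}T=T\,A_a(z),\qquad A_a(z)=P^{-1}\,e^{-a(\xi\star{}+z\partial)}(P)\in\cA\dbb{z,Q,x}.
\end{equation}
At $z=0$ we have $A_a(0)=P(0)^{-1}\exp(-a\,\xi\star)P(0)$. Since $q^\partial=e^{-z\partial}$, the case $a=1$ shows that $A(q)$ is regular at $q=1$, and proves (2). It also shows that $A_{1/m}(0)^m=A(1)$.

Now let $\zeta$ have order $m\ge2$, and put $q=\zeta e^{-w}$. Then $q^{m^2}=e^{-z}$ with $z=m^2w$. The substitution $q^\partial$ multiplies $Q^{md}$ by $e^{-(z/m)D\cdot d}$, and we have $e^{-D}\psi^m=\psi^me^{-D/m}$. So \eqref{eq:Aa} with $a=1/m$ gives
\[e^{-D}q^\partial\big(T^{(m)}\big)=T^{(m)}\,C(w),\qquad C(w)=\psi^mF_m\big(A_{1/m}(m^2w)\big)(\psi^m)^{-1}.\]
Since $\Delta_\zeta$ is independent of $Q$ and commutes with $D$, Theorem~\ref{thm:adelic}(2) yields
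\[A(q)=P_\zeta^{-1}\,C(w)\,q^\partial(P_\zeta).\]
Thus $A(q)$ is regular at $\zeta$. Set $w=0$. The series $C(0)$ is fixed by $\sigma$, so the product defining $\mathsf N_\zeta$ telescopes:
\[\mathsf N_\zeta(A(\zeta))=P_\zeta(0)^{-1}\,C(0)^m\,P_\zeta(0),\qquad C(0)^m=\psi^mF_m(A(1))(\psi^m)^{-1}.\]
Together with Lemma~\ref{lem:inA}, this proves (3).

Each coefficient of $A(q)$ is an $\cA$-valued rational function whose only possible finite poles are roots of unity. We have excluded these, so it is a polynomial. The operator $e^{-D}$ is the tensor product with $L^{-1}$, which preserves $K$. By \ref{T2}, the expansion of $A(q)$ at $q=0$ therefore has coefficients in $\End(K)$. This proves (1).
\end{proof}

For a module $W$, let $\Pi_W(y)=\det(y-A(1)\,|\,W)$.

\begin{proposition}\label{prop:eigenvalues}
There are pairwise distinct elements $\lambda_\alpha$, algebraic over $\Frac\bbZ\dbb{Q,x}$, such that for every module $W$
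\[\Pi_W(y)=\prod_\alpha(y-\lambda_\alpha)^{m_\alpha(W)}.\]
\end{proposition}

\begin{proof}
Let $k_0$ be an algebraically closed field containing $\bbQ\dbb x$ and the monomials $Q^d$. Embed $\Lambda$ in $k_0\dbb s$ by $Q^d\mapsto s^{D\cdot d}Q^d$, and extend this to an embedding of the algebraic closure of $\Frac\Lambda$ into the field of Puiseux series in $s$. Then $\partial$ becomes $s\partial_s$.

By Lemma~\ref{lem:derivative} and the chain rule, the eigenvalue of $\xi\star$ on $H_\alpha$ is $\chi_\alpha(\xi)=s\partial_su_\alpha$. At $s=0$ the operator $U$ is a cup product, so it has a single eigenvalue. Hence for $\alpha\ne\beta$ the series $u_\alpha-u_\beta$ has positive order. It is nonzero by Lemma~\ref{lem:derivative}, so $s\partial_s(u_\alpha-u_\beta)\ne0$. Thus the $\chi_\alpha(\xi)$ are distinct series of positive order, and the series $\lambda_\alpha=\exp(-\chi_\alpha(\xi))$ are distinct. The formula follows from Theorem~\ref{thm:curvature}(2). The $\lambda_\alpha$ are roots of the characteristic polynomial of $A(1)$ on $K$, which has coefficients in $\bbZ\dbb{Q,x}$.
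\end{proof}

\section{The spectral decomposition is rational}

In this section, we prove Theorem~\ref{intro:rational} by applying Theorem~\ref{thm:curvature} at roots of unity of prime order.

\begin{theorem}\label{thm:rational}
The spectral decomposition of every smooth projective variety is rational in the sense of Definition~\ref{def:properties}.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:even} we may work with the even part. Let $W$ be a module. We claim that
\begin{equation}\label{eq:integer}
\Pi_W(y)\in\bbZ\dbb{Q,x}[y].
\end{equation}
Granting this, we have $\Pi_{W^\gamma}=\gamma(\Pi_W)=\Pi_W$, and Proposition~\ref{prop:eigenvalues} gives $m_\alpha(W^\gamma)=m_\alpha(W)$.

The module $W$ is defined over a number field $E$, and has a lattice over the ring of integers $O_E$ that is stable under $\cO$. By Theorem~\ref{thm:curvature}(1), we can write $\Pi_W=\sum_jc_jy^j$ with $c_j\in O_E\dbb{Q,x}$.

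Let $p$ be a prime, $\zeta$ a root of unity of order $p$, and $\fp$ a prime of $E(\zeta)$ over $p$. By Theorem~\ref{thm:curvature}(3), the characteristic polynomial of $\mathsf N_\zeta(A(\zeta))$ on $W$ is $\sum_jF_p(c_j)y^j$. On the other hand $\zeta\equiv1$ modulo $\fp$, so that
\[\mathsf N_\zeta(A(\zeta))\equiv A(1)^p\pmod\fp.\]
In characteristic $p$, the characteristic polynomial of $A(1)^p$ is $\sum_jc_j^py^j$. Hence $F_p(c_j)\equiv c_j^p$ modulo $\fp$.

Let $c\in O_E$ be the coefficient of $Q^dx^a$ in $c_j$. Comparing the coefficients of $Q^{pd}x^{pa}$, we find $c\equiv c^p$ modulo $\fp$. This holds at every prime of $E$. So all but finitely many rational primes split completely in $\bbQ(c)$, and $c\in\bbQ$ by the Chebotarev density theorem. This proves \eqref{eq:integer}.
\end{proof}

\begin{corollary}\label{cor:rational}
Let $V$ be a simple $\bbQ$-representation of $G$ occurring in $H^*(X,\bbQ)$, and write $V\otimes\Qbar=(V_1\oplus\dots\oplus V_r)^{\oplus s(V)}$ with $V_j$ irreducible and distinct. Then $V_1,\dots,V_r$ have the same multiplicity $m_\alpha(V)$ in $H_\alpha$. If $s$ is a common multiple of the Schur indices $s(V)$, then
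\[H_\alpha^{\oplus s}\simeq\Big(\bigoplus_VV^{\oplus s\,m_\alpha(V)/s(V)}\Big)\otimes_\bbQ\Omega.\]
\end{corollary}

\begin{proof}
The space $W_j=\Hom_G(V_j,H^*(X,\Qbar))$ is a module, and the multiplicity of $V_j$ in $H_\alpha$ is $m_\alpha(W_j)$. The Galois group permutes the $V_j$, and hence the $W_j$, transitively. Apply Theorem~\ref{thm:rational}.
\end{proof}

\begin{remark}\label{rem:special}
At a value of the Novikov variables and of the Hodge class $\tau$ where $U$ converges, the characteristic polynomial $\prod_\alpha(y-u_\alpha)^{m_\alpha(W)}$ of $U$ on each $W$ specializes, and some of the $u_\alpha$ may merge. So every generalized eigenspace there has the character of a sum of atoms. Theorems \ref{intro:rational} and \ref{intro:integral} therefore hold at such points too. For example, they hold for the generalized eigenspaces of $c_1(X)\star$ in the small quantum cohomology of a Fano variety.
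\end{remark}

\section{The spectral decomposition is integral}

In this section, we prove Theorem~\ref{intro:integral} by applying Theorem~\ref{thm:curvature} at one root of unity of large $p$-power order.

Let $v$ be the valuation of $\Qbar_p$ with $v(p)=1$. For a finite extension $E$ of $\bbQ_p$, extend $v$ to $O_E\dbb{Q,x}$ by taking the minimum over all coefficients. This is a valuation, because the ring of series over the residue field is a domain. It is preserved by $F_m$. For matrices and polynomials, $v$ denotes the minimum over the entries or coefficients.

\begin{lemma}\label{lem:congruence}
Let $r\ge1$ and $c>0$. There is a constant $c'$, depending only on $p$, $r$ and $c$, with the following property. Let $\zeta\in E$ have order $p^k$, and let $B,B'$ be $r\times r$ matrices over $O_E\dbb{Q,x}$ with $v(B-B')\ge c$. Then
\[v\Big(\det\big(y-\mathsf N_\zeta(B)\big)-\det\big(y-\mathsf N_\zeta(B')\big)\Big)\ge k-c'.\]
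\end{lemma}

\begin{proof}
By Newton's identities, it suffices to prove such a bound for the traces of the $j$-th powers, $1\le j\le r$. Put $l=jp^k$. Since $\sigma^{p^k}=1$,
\[\tr\mathsf N_\zeta(B)^j=\tr\big(B\,\sigma(B)\cdots\sigma^{l-1}(B)\big).\]
Substitute $B=B'+(B-B')$ and expand. We obtain a sum of terms $f_I$, where $I\subset\bbZ/l$ is the set of positions at which $B-B'$ is chosen. We have $f_\emptyset=\tr\mathsf N_\zeta(B')^j$ and $v(f_I)\ge c|I|$. By cyclicity of the trace, $f_{I+1}=\sigma(f_I)$.

Let $I\neq\emptyset$ have an orbit of size $o$ under translation, and let $b=l/o$ be the order of its stabilizer. Then $|I|\ge b$ and $\sigma^of_I=f_I$. The orbit contributes $\sum_{i=0}^{o-1}\sigma^if_I$. On each monomial of $f_I$, the automorphism $\sigma$ acts by an $o$-th root of unity, so this sum multiplies the monomial by $o$ or by $0$. Hence the contribution has valuation at least
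\[v(o)+cb\ge k-\log_pb+cb.\]
The function $cb-\log_pb$ is bounded below for $b\ge1$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:roots}
Let $g,g'$ be monic polynomials of degree $r$ with integral coefficients in an algebraically closed valued field. Let $\lambda$ be integral, let $\rho>0$, and suppose that $v(g-g')>r\rho$. Then $g$ and $g'$ have the same number of roots in the disc $\{v(y-\lambda)\ge\rho\}$, counted with multiplicity.
\end{lemma}

\begin{proof}
Write $g(\lambda+y)=\sum g_iy^i$. By the theory of Newton polygons, the number of roots in the disc is the largest $i$ that minimizes $v(g_i)+i\rho$. The minimum is at most $r\rho$, since $g_r=1$. So neither the minimum nor the indices attaining it change when $g$ is replaced by $g'$.
\end{proof}

\begin{theorem}\label{thm:integral}
The spectral decomposition of every smooth projective variety is $p$-integral for every prime $p$.
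\end{theorem}

\begin{proof}
By Lemma~\ref{lem:even} we may work with the even part. Choose $f$ such that all simple modules $S$ of $\cO\otimes\bbF_{p^f}$ are absolutely simple. Choose a finite extension $E$ of $\bbQ_p$ that contains $\bbZ_{p^f}$ and over which the finitely many simple modules $W$ of $\cA\otimes\Qbar$ are defined. Let $c>0$ be the valuation of a uniformizer of $E$. In each simple $W$ choose an $\cO$-stable $O_E$-lattice, and let $d_{W,S}$ be the multiplicity of $S$ in its reduction. These multiplicities do not depend on the lattice and are additive in exact sequences. Applying this to the regular module shows that every $S$ has $d_{W,S}>0$ for some simple $W$.

We will construct integers $m_\alpha(S)\ge0$ such that, for all $S$ and all simple $W$,
\begin{equation}\label{eq:multiplicities}
\sum_\alpha m_\alpha(S)=\dim S,\qquad m_\alpha(W)=\sum_Sd_{W,S}\,m_\alpha(S).
\end{equation}
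This implies the theorem. Indeed, the quotient of $\cO\otimes\bbZ_{p^f}$ by its Jacobson radical is $\prod_S\End(S)$. In $\End(S)$ choose orthogonal idempotents of ranks $m_\alpha(S)$. Since $\cO\otimes\bbZ_{p^f}$ is finite over a complete local ring, they lift to orthogonal idempotents $\varepsilon_\alpha$ with sum $1$. The rank of an idempotent on a lattice equals its rank on the reduction. So by \eqref{eq:multiplicities}, $\varepsilon_\alpha$ has rank $m_\alpha(W)$ on every simple $W$, and by additivity on every module.

For each $S$, choose a basis and a matrix $A_S(q)$ over $\bbZ_{p^f}[q]\dbb{Q,x}$ that lifts the action of $A(q)$ on $S$. Let $\zeta$ have order $m=p^k$, with $k$ to be chosen, and put
\[g_S(y)=\det\big(y-\mathsf N_\zeta(A_S(\zeta))\big).\]
Take a basis of the lattice in $W$ adapted to a composition series of its reduction. In this basis, $A(q)$ is congruent, modulo the uniformizer of $E$, to a block triangular matrix whose diagonal blocks are the $A_S(q)$, each occurring $d_{W,S}$ times. By Theorem~\ref{thm:curvature}(3), the characteristic polynomial of $\mathsf N_\zeta(A(\zeta))$ on $W$ is $F_m(\Pi_W)$. So Lemma~\ref{lem:congruence}, applied over $E(\zeta)$, gives
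\begin{equation}\label{eq:approx}
v\Big(F_m(\Pi_W)-\prod_Sg_S^{\,d_{W,S}}\Big)\ge k-c'
\end{equation}
for all simple $W$, with $c'$ independent of $k$.

Let $\Omega'$ be an algebraic closure of $\Frac O_{E(\zeta)}\dbb{Q,x}$, with an extension of $v$. Extend the embedding $F_m\colon\Frac\bbZ\dbb{Q,x}\to\Omega'$ to the field generated by the $\lambda_\alpha$, and let $\lambda'_\alpha$ be their images. They are integral. By \eqref{eq:integer} and Proposition~\ref{prop:eigenvalues},
\[F_m(\Pi_W)=\prod_\alpha(y-\lambda'_\alpha)^{m_\alpha(W)}.\]
The $\lambda_\alpha$ are the distinct roots of a polynomial over $\bbZ\dbb{Q,x}$, so $\delta=\prod_{\alpha\ne\beta}(\lambda_\alpha-\lambda_\beta)$ is a nonzero element of $\Frac\bbZ\dbb{Q,x}$. Since $F_m$ preserves $v$, we have $v(\lambda'_\alpha-\lambda'_\beta)\le v(\delta)$ for $\alpha\ne\beta$. This bound does not depend on $k$.

Fix $\rho>v(\delta)$, so that the discs $\{v(y-\lambda'_\alpha)\ge\rho\}$ are disjoint. Choose $k$ with $k-c'>\rho\dim W$ for all simple $W$. Define $m_\alpha(S)$ to be the number of roots of $g_S$ in the disc around $\lambda'_\alpha$. By \eqref{eq:approx} and Lemma~\ref{lem:roots}, the second equality in \eqref{eq:multiplicities} holds. Summing it over $\alpha$ shows that all the roots of $\prod_Sg_S^{\,d_{W,S}}$ lie in the discs. Every $S$ occurs in some $W$, so the first equality holds as well.
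\end{proof}

\begin{corollary}\label{cor:integral}
For every prime $p$ there are an integer $f$ and a decomposition $K\otimes\bbZ_{p^f}=\bigoplus_\alpha K_\alpha$ with the properties stated in Theorem~\ref{intro:integral}.
\end{corollary}

\begin{proof}
Put $K_\alpha=\varepsilon_\alpha(K\otimes\bbZ_{p^f})$. The $\varepsilon_\alpha$ commute with $G$ because $\cA$ does. The multiplicity of an irreducible representation $V$ in $K_\alpha\otimes\Qbar_p$ is the rank of $\varepsilon_\alpha$ on $W=\Hom_G(V,H^*(X,\Qbar))$. This rank is $m_\alpha(W)$, which is the multiplicity of $V$ in $H_\alpha$.
\end{proof}

\section{The \texorpdfstring{$\bbQ$}{Q}-structure axiom in Hodge level \texorpdfstring{$n-2$}{n-2}}

In this section, we assume that $n\ge3$ and $h^{n,0}(X)=h^{n-2,0}(X)=0$. We show that $\cA$ acts on $N$ through a commutative semisimple algebra. In such an algebra an idempotent is determined by its ranks, so the results above become statements about the spectral projectors themselves.

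\begin{lemma}\label{lem:N}
The subspace $N$ is a sum of isotypic components of the $G$-representation $H$. It is stable under $\cA$, and it is annihilated by $\mu$ and by cup product with Hodge classes of positive degree.
\end{lemma}

\begin{proof}
By semisimplicity, $N$ is the sum of the simple substructures of $H^n$ that have a component of type $(n-1,1)$. A Tate twist of one of them inside $H$ has a component of type $(n-2,0)$, $(n-1,1)$ or $(n,2)$. The first and the last are excluded, since $h^{n,2}=h^{n-2,0}=0$. This proves the first claim, and hence stability under $\cA$. The last claim holds because $N$ lies in degree $n$.
\end{proof}

Thus $N$ is a direct summand of the quantum connection. On it, \eqref{eq:flat} becomes
\begin{equation}\label{eq:potential}
\partial_iU=h_i\star,\qquad\partial_DU=D\star.
\end{equation}

\begin{lemma}\label{lem:commute}
The coefficients of the series $U|_N$ are semisimple, commute with each other, and generate the image of $\cA$ in $\End(N)$.
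\end{lemma}

\begin{proof}
They generate by \eqref{eq:potential}. By Lemma~\ref{lem:N}, $N$ is primitive, so the intersection form polarizes it up to sign. The coefficients of $U$ are Hodge endomorphisms that are self-adjoint for the intersection form. So they are self-adjoint for the positive definite Hodge form, and hence semisimple.

Choose a real ample class $\omega$ and real numbers $w_i>0$ so generic that distinct monomials have distinct eigenvalues under $\theta=\partial_\omega+\sum w_i\tau^i\partial_i$. Only finitely many of these eigenvalues lie below any bound. Write $U|_N=\sum_{j\ge1}U_jy_j$, where the monomials $y_j$ have eigenvalues $\nu_1<\nu_2<\cdots$. By \eqref{eq:potential}, $\theta U$ is a quantum multiplication, so $[U,\theta U]=0$.

We show by induction on the dimension of the space that this identity forces semisimple operators $U_j$ to commute. Discarding scalar terms, we may assume that $U_1$ is not a scalar. Suppose that some $U_j$ does not commute with $U_1$, and take $j$ minimal. The coefficient of $y_1y_j$ in $[U,\theta U]$ is
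\[(\nu_j-\nu_1)[U_1,U_j]+\sum_{\substack{1<a<b<j\\ y_ay_b=y_1y_j}}(\nu_b-\nu_a)[U_a,U_b]=0.\]
The first term lies in the image of the semisimple operator $\operatorname{ad}U_1$, and the sum lies in its kernel. So $[U_1,U_j]=0$, a contradiction. Hence all $U_j$ preserve the eigenspaces of $U_1$, and we apply the induction hypothesis to these.
\end{proof}

\begin{theorem}\label{thm:level}
There is an orthogonal decomposition $N=\bigoplus_\alpha N_\alpha$ into rational Hodge substructures with the following properties.
\begin{enumerate}[wide]
\item We have $e_\alpha(N\otimes\Omega)=N_\alpha\otimes\Omega$. If $N_\alpha\ne0$, then $u_\alpha\in R$, and $U$ acts on $N_\alpha$ as the scalar $u_\alpha$.
\item We have $N\cap K=\bigoplus_\alpha(N_\alpha\cap K)$.
\item At any point of convergence with $\tau\in H^G\otimes\bbC$, the summand $N$ of the quantum connection has exponential type, and its Stokes filtration is split by sublattices of the Gamma-integral structure. In particular it satisfies the $\bbQ$-structure axiom.
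\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:commute}, $N\otimes\Qbar$ is a sum of one-dimensional modules $W$. On each of them $U$ acts by a series $u_W$ with algebraic coefficients, and $u_W$ determines $W$. We have $m_\alpha(W)=1$ if $u_W=u_\alpha$, and $m_\alpha(W)=0$ otherwise. By Theorem~\ref{thm:rational}, $\gamma(u_W)=u_{W^\gamma}=u_W$ for all $\gamma$. So all the eigenvalues of the coefficients of $U|_N$ are rational, and their joint eigenspaces $N_\alpha$ are defined over $\bbQ$. They are mutually orthogonal Hodge substructures, because the coefficients are self-adjoint Hodge endomorphisms. This proves (1).

Let $p$ be a prime and take $\varepsilon_\alpha$ from Theorem~\ref{thm:integral}. It acts on each one-dimensional $W$ as the scalar $m_\alpha(W)$, so its restriction to $N$ is the projector onto $N_\alpha$. The order $\cO$ preserves $N\cap K$. Hence this rational projector preserves $(N\cap K)\otimes\bbZ_{p^f}$. As $p$ is arbitrary, it preserves $N\cap K$. This proves (2).

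The Gamma-integral structure \cite{Iritani-integral,KKP} assigns to $a\in K$ the flat section
\[M(\tau,z)^{-1}z^{-\mu}z^{c_1(X)}\,\widehat\Gamma_X\cup(2\pi i)^{\deg/2}a,\]
up to a constant factor and with $Q=1$. By \eqref{eq:M}, \eqref{eq:potential} and Lemma~\ref{lem:N}, we have $M|_N=\exp(U/z)$, while $z^{-\mu}$, $z^{c_1(X)}$ and $\widehat\Gamma_X$ act on $N$ as the identity. So $a\in N_\alpha\cap K$ gives the flat section $(2\pi i)^{n/2}e^{-u_\alpha/z}a$. Each step of the Stokes filtration on $N$ is therefore spanned by the sections coming from some of the lattices $N_\alpha\cap K$. This proves (3).
\end{proof}

\begin{corollary}\label{cor:jacobian}
Let $X$ be a smooth projective threefold with $h^{1,0}=h^{3,0}=0$. Then its intermediate Jacobian is a product of principally polarized abelian varieties
\[J(X)=\prod_\alpha J_\alpha,\qquad H_1(J_\alpha,\bbQ)=N_\alpha.\]
In particular, if $J(X)$ is indecomposable as a principally polarized abelian variety, then $H^3(X)$ lies in a single atom, and for every curve class $d$ the two-point invariant $\langle a,b\rangle_{0,2,d}$ on $H^3(X)$ is a rational multiple of the intersection form.
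\end{corollary}

\begin{proof}
Here $N=H^3(X,\bbQ)$ is all of the odd cohomology. In the Atiyah--Hirzebruch spectral sequence, the only possible differential on $H^3(X,\bbZ)$ takes torsion values in $H^6(X,\bbZ)=\bbZ$, so it vanishes. Thus $N\cap K=H^3(X,\bbZ)/\text{torsion}$, which is unimodular. Its orthogonal summands $N_\alpha\cap K$ are then unimodular, which gives the product decomposition. If only one factor is nonzero, then $U|_N$ is a scalar. By \eqref{eq:potential} so is $D\star$ on $N$, and the last claim follows from the divisor equation.
\end{proof}

\end{document}
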